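\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\slo}{sl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{Toric $\nabla$-Einstein manifolds and spacelike translating solitons}}
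\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the classification of compact five-dimensional $\nabla$-Einstein manifolds by Brienza, Fino, Fowdar and Grantcharov, one case is described only locally, by a sixth order equation for a K\"ahler potential. We settle this case under toric symmetry. A transverse K\"ahler class contains a solution if and only if $c_1^2=0$ and a Futaki invariant vanishes. The solution is unique and is a limit of the Sasaki with torsion flow. It follows that a compact simply connected $5$-manifold with torsion-free homology is $\nabla$-Einstein exactly when it is $\#_k(S^2\times S^3)$ with $k\ge1$. We also obtain simply connected non-K\"ahler Bismut--Hermite--Einstein threefolds with any second Betti number, and we determine the diffeomorphism types of the regular ones. The proofs identify toric solutions with spacelike translating solitons of mean curvature flow.
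\end{abstract}

{\small\noindent 2020 \textbf{Mathematics Subject Classification:} 53C25, 53C55, 53E10, 53E30.\\
\textbf{Keywords:} Sasaki with torsion; $\nabla$-Einstein manifolds; Box equation; translating solitons.}

\tableofcontents

\section{Introduction}

Connections with closed skew-symmetric torsion and reduced holonomy extend Calabi--Yau geometry beyond the K\"ahler setting. In even dimension one is led to \emph{Bismut--Hermite--Einstein} (BHE) metrics, which are pluriclosed and have vanishing Bismut Ricci form \cite{GJS}. In odd dimension one starts from a \emph{Sasaki with torsion} manifold $(M,\varphi,\xi,\eta,g)$, that is, a normal almost contact metric manifold with $\xi$ Killing. It carries the Friedrich--Ivanov connection $\nabla$, whose torsion is a $3$-form $H$ \cite{FI}. Brienza, Fino, Fowdar and Grantcharov \cite{BFFG} call the structure \emph{strong} if $dH=0$, and \emph{$\nabla$-Einstein} if in addition the Ricci form $\rho^\nabla$ vanishes.

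Their classification of compact $\nabla$-Einstein $5$-manifolds \cite[Theorem 1.2]{BFFG} has four cases. In three of them $M$ is $\nabla$-flat or a mapping torus of a Ricci-flat K\"ahler surface, and $\pi_1(M)$ is infinite. In the fourth the conclusion is local. The transverse metric is conformal to a K\"ahler metric $\tilde\omega$ whose Ricci form $\rho$ and scalar curvature $R$ satisfy the \emph{Box equation} of \cite{GK},
\begin{equation}\label{eq:box}
\tfrac12\,dd^cR\wedge\tilde\omega=\rho\wedge\rho,\qquad R>0 .
\end{equation}
This does not say which manifolds and K\"ahler classes occur, or whether solutions are unique. BHE threefolds reduce to the same equation with one more term \cite{ABLS}.

Explicit solutions on $S^2\times S^3$ were found by Couzens, Gauntlett, Martelli and Sparks \cite{CGMS}. Apostolov, Lahdili and Lee \cite{ALL} extended them to BHE metrics on $S^3\times S^3$, and found obstructions of Futaki and Matsushima type. Examples of cohomogeneity one are given in \cite{PR}. By gluing, Apostolov, Lahdili, Lee and Rochon \cite{ALLR} obtained solutions on $\#_9(S^2\times S^3)$ and on two further simply connected $6$-manifolds, in classes near the boundary of the K\"ahler cone. An example on $\#_5(S^2\times S^3)$ is announced in \cite{Bri}. Streets \cite{St2} proved topological restrictions, and asked whether BHE manifolds with free abelian fundamental group have infinitely many topological types.

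We give an existence and uniqueness theorem for the whole toric case, parallel to the results of \cite{WZ,FOW} on Einstein metrics. Let $w_1,\dots,w_d\in\Z^2$ be a cyclic sequence whose consecutive differences are primitive and generate $\Z^2$. Let $o\in\R^2$ be such that the vectors $\nu_a=w_a-o$ turn once around the origin, with $\det(\nu_a,\nu_{a+1})>0$. The polygon need not be convex, and $o$ need not be rational. As recalled in Section~2, these data define a compact simply connected $5$-manifold $M(w,o)$ with a $T^3$-action, a vector field $\xi$ and a transverse complex structure. A Sasaki with torsion structure is \emph{compatible} if it is $T^3$-invariant and induces this $\xi$ and this complex structure. The transverse K\"ahler classes correspond to the vectors $\ell\in\R^d_{>0}$ with $\sum\ell_a\nu_a=0$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item Every compact simply connected $\nabla$-Einstein $5$-manifold with an effective action of $T^3$ by automorphisms is, up to a homothety and the sign of $(\xi,\eta)$, a compatible structure on some $M(w,o)$.
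\item $M(w,o)$ has a compatible $\nabla$-Einstein structure with $[\tilde\omega]$ proportional to a given K\"ahler class $\ell$ if and only if there are covectors $q_1,\dots,q_d$ with
\begin{equation}\label{eq:crit}
q_a(\nu_a)=1,\qquad q_a(\nu_{a+1})+q_{a+1}(\nu_a)=2,\qquad \sum_a\ell_aq_a=0 .
\end{equation}
\item This structure is unique up to equivariant diffeomorphisms preserving $\xi$ and the transverse complex structure.
\end{enumerate}
\end{thm}

The first two conditions in \eqref{eq:crit} are solvable exactly when the basic class $c_1^2$ vanishes. The third then expresses the vanishing of the Futaki invariant. The structures are produced by the flow of \cite[Section 6]{BFFG}, for which short-time existence is proved there.

\begin{thm}\label{thm:flow}
Suppose that \eqref{eq:crit} is solvable for some K\"ahler class. Start the Sasaki with torsion flow at any compatible strong structure on $M(w,o)$ whose fundamental form vanishes on the torus orbits. Then the flow exists for all time and converges smoothly to a $\nabla$-Einstein structure.
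\end{thm}

The analysis allows any number $r\ge0$ of extra terms in \eqref{eq:box}. The case $r=1$ governs BHE threefolds, and $r=2$ appears in the seven-dimensional analysis of \cite{BFFG}.

\begin{thm}\label{thm:orb}
Let $S$ be a compact toric orbifold surface with a K\"ahler class $\Omega$. Let $\beta_1,\dots,\beta_r\in H^2(S,\R)$ satisfy $\beta_j\cdot\Omega=0$, and for $\tilde\omega\in\Omega$ let $\alpha_j\in2\pi\beta_j$ be harmonic. The equation
\begin{equation}\label{eq:gbox}
\mathcal E(\tilde\omega):=\rho\wedge\rho+\sum_j\alpha_j\wedge\alpha_j-\tfrac12\,dd^cR\wedge\tilde\omega=0,\qquad R>0,
\end{equation}
has a toric solution in $\Omega$ if and only if $c_1^2+\sum\beta_j^2=0$ and the Futaki invariant $\int_S\mu\,\mathcal E(\tilde\omega)$ vanishes. Here $\mu$ is the moment map of any toric metric $\tilde\omega\in\Omega$. The toric solution is unique up to the action of the complex torus.
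\end{thm}

The necessity of the two conditions is due to \cite{ALL}. The next two consequences, proved in Section~6, have no symmetry hypothesis.

\begin{thm}\label{thm:top5}
A compact simply connected $5$-manifold with torsion-free second homology admits a $\nabla$-Einstein structure if and only if it is diffeomorphic to $\#_k(S^2\times S^3)$ for some $k\ge1$.
\end{thm}

Put $N_k=\#_{k-1}(S^2\times S^4)\,\#_k(S^3\times S^3)$. A non-K\"ahler BHE threefold is \emph{regular} if its two canonical Killing fields generate a free $T^2$-action.

\begin{thm}\label{thm:top6}
\begin{enumerate}
\item For every $k\ge1$, both $N_k$ and $S^1\times\#_k(S^2\times S^3)$ admit non-K\"ahler BHE structures.
\item A compact simply connected $6$-manifold admits a regular non-K\"ahler BHE structure if and only if it is diffeomorphic to $N_k$ with $k\in\{1,3,4,5,6,7,8\}$.
\end{enumerate}
\end{thm}

The first part answers the question of Streets. In the second part, the restriction to $N_k$ with $k\le8$ is from \cite{St2}, and the problem of deciding which of these occur was posed in \cite{ALLR}. We do not obtain an existence criterion without toric symmetry, and we do not decide whether $H_2$ can have torsion.

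In Section~3 we show that a toric strong structure is a spacelike surface in $\R^{2,3+r}$, asymptotic to the cone over a lightlike polygon. The flow becomes mean curvature flow, and \eqref{eq:gbox} becomes the second order system for translating solitons. Section~4 contains estimates which are uniform up to the degenerate torus orbits, and Section~5 proves existence and uniqueness.

Spacelike submanifolds were used to encode special geometries by Hitchin \cite{Hit} and Donaldson \cite{Don}, and lightlike polygons bound maximal surfaces in \cite{TW}. For spacelike mean curvature flow, and the use of the squared distance as a cutoff, see \cite{Eck,LL}. Entire translating solitons of codimension one are constructed in \cite{Ding,SX}. Our higher order estimates adapt arguments for the pluriclosed flow \cite{St1,GJS}, and the uniqueness proof adapts the contact set method of Cabr\'e and Brendle \cite{Cab,Bre}.

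\section{Preliminaries}

\subsection{Sasaki with torsion structures}
A Sasaki with torsion structure with Reeb field $\xi$ consists of a transverse Hermitian structure $(J,g^T)$ and a connection form $\eta$ for $\xi$ with $d\eta$ of type $(1,1)$. We put $\omega=g^T(J\cdot,\cdot)$, which is $-F$ in \cite{BFFG}. In dimension five the Lee form $\theta$ is defined by $d\omega=\theta\wedge\omega$. By \cite[Section 5]{BFFG},
\begin{equation}\label{eq:bffg}
dH=d\eta\wedge d\eta-dd^c\omega,\qquad \rho^\nabla=\rho^B-d(c\eta),\qquad c=-\Lambda_\omega d\eta .
\end{equation}
Here $\rho^B=-\rho^{C}-dJ\theta$, where $\rho^C$ is the transverse Chern--Ricci form with its usual sign. On strong structures the flow of \cite[Section 6]{BFFG} is
\begin{equation}\label{eq:stflow}
\partial_t\eta=-d^cc,\qquad \partial_t\omega=2\big((\rho^B)^{1,1}-c\,d\eta\big).
\end{equation}
Suppose $M^5$ is compact, simply connected and $\nabla$-Einstein. By \cite[Section 5.1]{BFFG}, $c$ is a non-zero constant and $\omega$ is conformal to a transverse K\"ahler form $\tilde\omega$ with Ricci form $-c\,d\eta$. A homothety and a change of sign of $(\xi,\eta)$ make $c=1$.

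\subsection{Fans and toric metrics}
Let $\ft=\R^2$. A \emph{fan} is a cyclic sequence $\nu_1,\dots,\nu_d\in\ft$ turning once around the origin, with $\Delta_a:=\det(\nu_a,\nu_{a+1})>0$. Let $\sigma_a$ be the cone spanned by $\nu_a,\nu_{a+1}$. In \emph{chart $a$} we write $x=x^1\nu_a+x^2\nu_{a+1}$, let the indices $1,2$ stand for $a,a+1$, and set
\[
\zeta_i=e^{-x^i-\sqrt{-1}\vartheta^i},\qquad s_i=|\zeta_i|^2,\qquad d^cx^i=Jdx^i=d\vartheta^i .
\]
The quadrants $\{s_1,s_2\ge0\}$ glue to a compact surface with corners $\bar\ft$, which has one edge for each $\nu_a$. A function of $s$ is smooth if and only if it is smooth as a function of $\zeta\in\C^2$. We write $\cO(s_1)$ for $s_1$ times a smooth function of $s$, and similarly for other monomials. Derivatives $\partial_i$ and $D$ are taken in the linear coordinates $x$.

A function $f$ on $\ft$ \emph{has slopes} $\slo_af$ if $f-x^1\slo_1f-x^2\slo_2f$ is smooth in $s$ in every chart. Gluing linear functions by a partition of unity on $\bar\ft$ produces functions with any prescribed slopes.

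A \emph{toric metric} is a positive symmetric matrix $g=(g_{ij}(x))$ such that $\omega_g=g_{ij}\,dx^i\wedge d\vartheta^j$ extends to a Hermitian form on $\C^2$ in every chart. Equivalently, $g_{ii}/s_i$ is smooth and positive, and $g_{12}=\cO(s_1s_2)$. Direct computation gives
\begin{equation}\label{eq:lee}
\theta_l=\partial_l\log\det g-g^{ij}\partial_ig_{jl},\qquad
\rho^B=\tfrac12\,dJ(d\log\det g-2\theta).
\end{equation}

The toric K\"ahler metrics have the form $D^2\psi$, where $\psi$ has slopes \cite{Gui}. The moment map $\mu=d\psi$ sends $\bar\ft$ onto the polygon $\{\mu(\nu_a)\le\slo_a\psi\}$. Its sides are the vectors $\ell_a(\psi)\det(\nu_a,\cdot)$, with $\ell_a(\psi)>0$. The vector $\ell(\psi)$ represents the K\"ahler class, and it determines the slopes of $\psi$ up to those of a linear function. The slopes of K\"ahler potentials form an open cone $\cK\subset\R^d$, defined by $\ell_a>0$. If $C^{ij}$ is the cofactor matrix of $D^2\psi$, Stokes' theorem gives
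\begin{equation}\label{eq:stokes}
\int_\ft C^{ij}\partial_i\partial_jf\,dx=\oint(\partial_1f\,d\mu_2-\partial_2f\,d\mu_1)=\sum_a\ell_a(\psi)\slo_af .
\end{equation}
The class of $dd^cf$ is $2\pi\sum(\slo_af)D_a$, where $D_a$ are the toric divisors. Recall that $c_1=\sum D_a$, that $\sum\nu_aD_a=0$, that $D_a\cdot D_{a+1}=1/\Delta_a$, and that non-adjacent divisors are disjoint.

\subsection{Total spaces}
A \emph{lift} of the fan consists of a vector space $\fg=\ft\oplus\mathfrak v$, a lattice $\Lambda\subset\fg$, and vectors $v_a=(\nu_a,b_a)\in\Lambda$ such that each pair $v_a,v_{a+1}$ is part of a basis of $\Lambda$. The cones spanned by these pairs define a smooth toric variety $Y$ with open orbit $\fg^\C/2\pi\sqrt{-1}\Lambda$. Real translations by $\mathfrak v$ act freely and properly on $Y$. The quotient $M=Y/\mathfrak v$ is a compact manifold with $\pi_1(M)=\Lambda/\sum\Z v_a$.

The torus $T=\fg/2\pi\Lambda$ acts on $M$ with orbit space $\bar\ft$. The subalgebra $\mathfrak v$ of its Lie algebra acts locally freely, and the $\zeta_i$ are local transverse holomorphic coordinates. Every fan has a lift: take $\Lambda=\Z^d$ with its standard basis. The manifold $M(w,o)$ is the lift with $\Lambda=\Z^3$, $v_a=(w_a,1)$, and $\mathfrak v$ spanned by $\xi=(o,1)$. For this lift $b_a=1$.

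Let $\vartheta'$ be the angular coordinate along $\mathfrak v$. The invariant $\mathfrak v$-valued connection forms with curvature of type $(1,1)$ are
\begin{equation}\label{eq:eta}
\eta=d\vartheta'-d^cz+df,\qquad \slo_az=b_a,\quad f\in C^\infty(\bar\ft,\mathfrak v).
\end{equation}
Indeed, these forms are smooth because $d\vartheta'-b_1d\vartheta^1-b_2d\vartheta^2$ is smooth in each chart. Two invariant connection forms differ by $\chi+J\chi'$, with $\chi,\chi'$ smooth combinations of the $dx^i$. The differential of this form has type $(1,1)$ exactly when $\chi$ and $\chi'$ are closed. The term $df$ in \eqref{eq:eta} is removed by a diffeomorphism along $\mathfrak v$, and we omit it.

\section{Strong structures as spacelike surfaces}

Fix a fan and an integer $r\ge0$. Consider
\[
\V=\ft\oplus\ft^*\oplus\R^{1+r},\qquad \ip XX=y(x)-|z|^2\quad\text{for } X=(x,y,z).
\]
This form has signature $(2,3+r)$ and is negative semidefinite on $\V_0=\{x=0\}$. Write $z=(z^0,\dots,z^r)$ and $\tau=z^0$. Let $e$ be the unit vector of the $\tau$-axis, so that $\ip eX=-\tau$. The \emph{shears} $y\mapsto y+\kappa\det(x,\cdot)$, $\kappa\in\R$, are isometries fixing $e$.

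\begin{defn}
A \emph{null polygon} is a sequence $n_a=(\nu_a,q_a,b_a)\in\V$ with $\tau(n_a)=1$ and $\ip{n_a}{n_a}=\ip{n_a}{n_{a+1}}=0$. It is \emph{balanced} if the set
\[
\cP=\Big\{\ell\in\R^d_{>0}:\ \sum\ell_an_a=e\Big\}
\]
is non-empty. An \emph{admissible surface} is a graph $X(x)=(x,y(x),z(x))$ over $\ft$ which has slopes, with $\slo_a\tau=1$, and whose induced metric $g=\sym Dy-dz\cdot dz$ is toric. It is a \emph{translator} if $LX=e$, where $L=g^{ij}\partial_i\partial_j$.
\end{defn}

In a chart an admissible surface has the form $X=x^1n_1+x^2n_2+Z(s)$, where $n_a=\slo_aX$ and $Z$ is smooth with values in $\V_0$. Since $g_{ij}$ vanishes at $s=0$, the slopes form a null polygon. Since $g_{12}$ vanishes on the edges, $\ip{n_a}X$ equals a constant $h_a$ on the $a$-th edge. We call $h\in\R^d$ the vector of \emph{heights}, and put
\[
u_a(p)=h_a-\ip{n_a}p\quad(p\in\V),\qquad u_a=u_a(X).
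\]
In the chart, with $\hat z=z(Z)$, we then have
\begin{equation}\label{eq:gu}
u_i=\cO(s_i),\qquad g_{ij}=-\partial_iu_j-\partial_ju_i-\partial_i\hat z\cdot\partial_j\hat z .
\end{equation}
Translating the surface by $v\in\V$ adds $\ip{n_a}v$ to $h_a$. If $f$ has slopes, adding $(0,df,0)$ to $X$ adds $D^2f$ to $g$ and $\frac12\slo_af$ to $h_a$. Neither operation changes the null polygon.

\begin{lem}\label{lem:dict}
Let $z:\ft\to\R^{1+r}$ have slopes $b_a$ with $b^0_a=1$, and put $\beta_j=\sum_ab_a^jD_a$, so that $\beta_0=c_1$.
\begin{enumerate}
\item A toric metric $g$ satisfies $dd^c\omega_g=\sum_{j=0}^r(dd^cz^j)^2$ if and only if it is induced on an admissible surface with last component $z$.
\item A null polygon with these $b_a$ exists if and only if $\sum_{j=0}^r\beta_j^2=0$. It is unique up to a shear.
\item Each such polygon consists of the slopes of an admissible surface with last component $z$.
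\end{enumerate}
\end{lem}

\begin{proof}
1. For a symmetric tensor $k$ put $I(k)=\partial_1^2k_{22}+\partial_2^2k_{11}-2\partial_1\partial_2k_{12}$. Relative to $dx^1\wedge d\vartheta^1\wedge dx^2\wedge d\vartheta^2$, the coefficient of $dd^c\omega_g$ is $I(g)$. The coefficient of $(dd^cz^j)^2$ is $2\det D^2z^j=-I(dz^j\otimes dz^j)$. The equation is therefore $I(g+dz\cdot dz)=0$. This is Saint-Venant's condition for solving $\sym Dy=g+dz\cdot dz$ on the plane.

It remains to see that a solution $y$ has slopes. In a chart put $\hat z=z-x^1b_1-x^2b_2$ and $\hat y_i=y_i-b_i\cdot(z+\hat z)$. Then $\sym D\hat y=g+d\hat z\cdot d\hat z$. The diagonal entries give $\hat y_1=\cO(s_1)+k_1(x^2)$ and $\hat y_2=\cO(s_2)+k_2(x^1)$. The remaining entry gives $k_1'(x^2)+k_2'(x^1)=\cO(s_1s_2)$, so $k_1$ and $k_2$ are affine. The slopes found in adjacent charts agree, since both equal $\lim_{A\to\infty}y(A\nu_a)/A$.

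2. The conditions on a null polygon say that, for some numbers $\kappa_a$,
\[
q_a(\nu_a)=|b_a|^2,\quad q_a(\nu_{a+1})=b_a\cdot b_{a+1}+\kappa_a\Delta_a,\quad q_a(\nu_{a-1})=b_a\cdot b_{a-1}-\kappa_{a-1}\Delta_{a-1}.
\]
The linear relation among $\nu_{a-1},\nu_a,\nu_{a+1}$ is $\sum_{a'}(D_a\cdot D_{a'})\nu_{a'}=0$. So $q_a$ exists if and only if
\[
\kappa_{a-1}-\kappa_a=\gamma_a:=\sum_jb_a^j\,\beta_j\cdot D_a .
\]
This system is solvable if and only if $0=\sum\gamma_a=\sum\beta_j^2$. The $\kappa_a$ are then unique up to a common constant, which corresponds to a shear.

3. Glue the linear maps $x^1n_1+x^2n_2$ by a partition of unity on $\bar\ft$. This gives a graph $(x,y_0,z_0)$ with slopes $n_a$ on which $\ip{n_a}X$ vanishes along the $a$-th edge. Adding $(0,2f\cdot dz_0,f)$, with $f=z-z_0$, preserves both properties. By \eqref{eq:gu}, the induced tensor defines a smooth $(1,1)$-form in each chart. It becomes positive after we add $(0,A\,d\psi,0)$, with $\psi$ a K\"ahler potential and $A$ large.
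\end{proof}

The identity $2\ip{\partial_i\partial_jX}{\partial_lX}=\partial_ig_{jl}+\partial_jg_{il}-\partial_lg_{ij}$ reads
\begin{equation}\label{eq:chr}
\partial_i\partial_jy_l=\partial_ig_{jl}+\partial_jg_{il}-\partial_lg_{ij}+2\,\partial_i\partial_jz\cdot\partial_lz .
\end{equation}
Taking the trace and using \eqref{eq:lee}, we get
\begin{equation}\label{eq:Ly}
Ly=d\log\det g-2\theta+2\,Lz\cdot dz .
\end{equation}
The normal part of $LX$ is the mean curvature vector. Thus
\begin{equation}\label{eq:mcf}
\partial_tX=LX-e
\end{equation}
is mean curvature flow, composed with a translation and written as a graph. By a solution of \eqref{eq:mcf} we mean a family of admissible surfaces with fixed slopes and heights, for which $Z$ is smooth in $(s,t)$. Define the weighted area
\[
\cA=\int_\ft e^{-\tau}dA_g,\qquad dA_g=\sqrt{\det g}\,dx .
\]

\begin{prop}\label{prop:dict}
\begin{enumerate}
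\item Let $X$ be a translator and $\lambda=e^\tau\sqrt{\det g}$. Then $\lambda^{-1}g=D^2\psi$ is a toric K\"ahler metric solving \eqref{eq:gbox}, with $R=2\lambda$, $\rho=dd^c\tau$ and $\alpha_j=dd^cz^j$. Every toric solution arises in this way.
\item The \emph{weights} $\bar\ell=\ell(\psi)/\cA$ of a translator belong to $\cP$. For every $f$ with slopes,
\begin{equation}\label{eq:flux}
\int_\ft Lf\;e^{-\tau}dA_g=\cA\sum_a\bar\ell_a\slo_af .
\end{equation}
\item Let $r=0$. An admissible surface defines a strong structure $(\omega_g,\ \eta=d\vartheta'-d^c\tau)$ on $M(w,o)$. Translators give $\nabla$-Einstein structures, and solutions of \eqref{eq:mcf} give solutions of \eqref{eq:stflow}.
\end{enumerate}
\end{prop}

\begin{proof}
1. The function $\lambda$ is smooth and positive on $\bar\ft$. When $Lz=(1,0,\dots,0)$, equation \eqref{eq:Ly} becomes $Ly=2(d\log\lambda-\theta)$. So for a translator $\lambda^{-1}g$ is K\"ahler, with determinant $e^{-2\tau}$. Hence $\rho=dd^c\tau$ and $R=2\lambda L\tau=2\lambda$. The forms $\alpha_j$ are closed and primitive, so harmonic, and Lemma~\ref{lem:dict} gives \eqref{eq:gbox}.

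Conversely, given a solution $D^2\psi$, put $g=\frac R2D^2\psi$ and $\tau=-\frac12\log\det D^2\psi$. Write $\alpha_j=dd^cz^j$, where the slopes of $z^j$ are any fixed numbers representing $\beta_j$. Lemma~\ref{lem:dict} gives an admissible surface. It has $Lz=(1,0,\dots,0)$ and $\theta=d\log\lambda$, so $LX=e$.

2. We have $Lf\,e^{-\tau}dA_g=C^{ij}\partial_i\partial_jf\,dx$, so \eqref{eq:flux} is \eqref{eq:stokes}. Taking $f=X$ gives $\sum\bar\ell_an_a=e$.

3. The structure is strong by \eqref{eq:bffg} and Lemma~\ref{lem:dict}, and $c=L\tau$. By \eqref{eq:lee} and \eqref{eq:Ly}, $\rho^B=\frac12dJ(Ly-2c\,d\tau)$. For a translator $c=1$ and $\rho^B=d\eta$, so $\rho^\nabla=0$. Along \eqref{eq:mcf} we have $\partial_t\eta=-d^cc$ and
\[
\partial_tg=\sym D(Ly)-2\sym(dc\otimes d\tau)=\sym D(Ly-2c\,d\tau)+2c\,D^2\tau .
\]
This is \eqref{eq:stflow}.
\end{proof}

In the next lemma an invariant $4$-form is integrated by integrating its coefficient over $\ft$. On a toric orbifold this is the usual integral up to a positive factor.

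\begin{lem}\label{lem:fut}
Let $(n_a)$ be a null polygon, and let $\psi$ be a K\"ahler potential with $\sum_a\ell_a(\psi)b_a^j=0$ for $j\ge1$. Then $\int\mu\,\mathcal E(\tilde\omega)=\sum_a\ell_a(\psi)q_a$, where $\tilde\omega=dd^c\psi$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:dict}, choose an admissible surface with $\tau=-\frac12\log\det D^2\psi$ and $dd^cz^j=\alpha_j$. The forms $\alpha_j$ are primitive by the hypothesis. Contract \eqref{eq:chr} with the divergence-free matrix $C^{ij}$, integrate, and use \eqref{eq:stokes} on the left. There are no boundary terms on the right, because $C^{ij}g_{jl}=\cO(s_1s_2)$. We obtain
\[
\sum_a\ell_a(\psi)(q_a)_l=\int dd^c\mu_l\wedge\omega_g+2\int\partial_l\tau\;\rho\wedge\tilde\omega .
\]
The first integral is $\int\mu_l\,dd^c\omega_g=\int\mu_l(\rho^2+\sum\alpha_j^2)$. Since $2\partial_l\tau=-\Lambda_{\tilde\omega}dd^c\mu_l$, the second term is $-\frac12\int R\,dd^c\mu_l\wedge\tilde\omega=-\frac12\int\mu_l\,dd^cR\wedge\tilde\omega$.
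\end{proof}

\section{A priori estimates}

In Sections~4 and~5 we fix a balanced null polygon, and all surfaces have these slopes. Let $\cC\subset\R^d$ be the set of heights of admissible surfaces. By Lemma~\ref{lem:dict} and the remarks before it, $\cC$ is non-empty and open, and $\cC+\cK\subset\cC$. We fix a Euclidean norm $|\cdot|$ on $\V$.

\subsection{The position of an admissible surface}
Let $\V'$ be the span of the $n_a$, which contains $e$, and let $\V''$ be its orthogonal space. We claim that $\V''$ is negative definite. Each pair $n_a,n_{a+1}$ spans a maximal isotropic subspace. Hence $v\in\V''$ has $\ip vv\le0$, with equality only if $v$ lies in all these planes. In that case $v$ is a multiple of every $n_{a+1}-n_a$, because $\tau(v)=0$. The points $\nu_a$ are not collinear, so $v=0$. Thus $\V=\V'\oplus\V''$, and we write $X=X'+X''$.

The component $X''$ is smooth on $\bar\ft$ and satisfies $\partial_tX''=LX''$ along the flow. In the charts $L$ is the Chern Laplacian. By the maximum principle, the convex hull of the image of $X''$ does not increase in time. On a translator $X''$ is constant.

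By \eqref{eq:gu}, $-2\partial_iu_i\ge g_{ii}$ for $i=1,2$. Hence $u_i>0$ wherever $s_i>0$, and all the $u_a$ are positive on $\ft$. For $\ell\in\cP$ this gives
\begin{equation}\label{eq:proper}
\tau+\ell\cdot h=\sum_a\ell_a|u_a|,\qquad |X'|\le C(\tau+\ell\cdot h+|h|).
\end{equation}
In particular $\tau\to+\infty$ as $x\to\infty$. For $p\in\V$ put $Q_p=\ip{X-p}{X-p}$. By \eqref{eq:gu},
\begin{equation}\label{eq:Q}
Q_p-2x^1u_1(p)-2x^2u_2(p)\quad\text{is bounded on the cone of each chart.}
\end{equation}
For $\delta\ge0$ let $P_a^\delta$ be the set of $p\in\V$ with $u_a(p),u_{a+1}(p)\ge0$ and $u_{a'}(p)\ge\delta$ for all other indices $a'$.

\begin{lem}\label{lem:points}
Let $X$ be an admissible surface.
\begin{enumerate}
\item There are $\delta>0$ and points $p_a\in P_a^{2\delta}$ with $u_a(p_a)=u_{a+1}(p_a)=0$.
\item Suppose such points are given, with $0\le\delta\le1$. For every $x\in\ft$ there are an index $a$ and a point $p\in P^\delta_a$ with
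\[
x\in x(p)+\sigma_a,\qquad Q_p(x)\le0,\qquad |p|\le C .
\]
The constant $C$ depends only on bounds for $|h|$ and the $|p_a|$.
\end{enumerate}
\end{lem}

\begin{proof}
1. In chart $a$ take $p_a=Z(0)+A(n_1+n_2)$ with $A$ large, and let $a'\ne a,a+1$. Positivity of $u_{a'}$ on $\sigma_a$ gives $\ip{n_{a'}}{n_i}\le0$ for $i=1,2$. If one of these products is negative, then $u_{a'}(p_a)>0$ for large $A$. Otherwise $n_{a'}=k_1n_1+k_2n_2$, and we may assume $k_1<0$ since $\nu_{a'}\notin\sigma_a$. Then $u_{a'}=u_{a'}(p_a)+k_1u_1+k_2u_2$. Evaluating at a point with $s_2=0<s_1$ gives $u_{a'}(p_a)\ge-k_1u_1>0$.

2. Suppose that $x=x(p)+k_1\nu_a+k_2\nu_{a+1}$, with $k_i\ge0$ and $k_iu_i(p)=0$. Then $X(x)-p-k_1n_1-k_2n_2\in\V_0$, and its square is non-positive. Expanding it gives $Q_p+2k_1u_1+2k_2u_2\le0$. So it suffices to find such a representation with $p\in P_a^\delta$ bounded.

The translated cones $x(p_a)+\sigma_a$ and the half-strips $[x(p_{a-1}),x(p_a)]+\R_{\ge0}\nu_a$ cover $\ft$ outside a ball of controlled radius. Indeed, a distant point $x$ outside the translated cones is at bounded distance from some ray $\R_{\ge0}\nu_a$, and $\det(\nu_a,x)$ lies between its values at $x(p_{a-1})$ and $x(p_a)$. On a translated cone take $p=p_a$. On a half-strip take the corresponding $p\in[p_{a-1},p_a]$. It has $u_a(p)=0$ and lies in $P^\delta_{a-1}$ or $P_a^\delta$, according to which endpoint is nearer. Inside the ball take $p=(x,0,0)+Ae$, with $A$ so large that $u_a(p)\ge1$ for all $a$.
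\end{proof}

\subsection{The Gauss map}
The tangent plane defines a positive inner product $G$ on $\V$ by
\[
\|v\|^2=G(v,v)=\ip{v^\top}{v^\top}-\ip{v^\perp}{v^\perp}=2\,|d\ip vX|_g^2-\ip vv .
\]
Its determinant is constant. Along \eqref{eq:mcf} the Gauss map evolves by the harmonic map flow, as in \cite{Wa}. In our coordinates this is checked as follows. The time derivative of the Gauss map and the $g$-trace of its second coordinate derivatives are both maps from the tangent space to the normal space. Both send $\partial_lX$ to $\big(g^{ij}\partial_i\partial_j\partial_lX+\partial_lg^{ij}\,\partial_i\partial_jX\big)^\perp$. The Grassmannian of positive planes is totally geodesic in the space of inner products, so
\begin{equation}\label{eq:gauss}
G^{-1}\partial_tG=g^{ij}\partial_i(G^{-1}\partial_jG).
\end{equation}
The same equation holds for the induced inner product on $\Lambda^2\V$. It says that $(L-\partial_t)G=g^{ij}\partial_iG\,G^{-1}\partial_jG$. The Cauchy--Schwarz inequality then yields
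\begin{equation}\label{eq:sub}
(L-\partial_t)\log\|v\|\ge0\qquad\text{for constant non-zero } v\in\V\text{ or }v\in\Lambda^2\V .
\end{equation}

In chart $a$ define $E^i\in\V$ by $\ip{E^i}X=x^i$. Let $K_0,\dots,K_r\in\V_0$ be orthogonal to $n_1,n_2$, with $z(K_j)$ the standard basis of $\R^{1+r}$. Let $\hat G_a$ be the Hermitian matrix of $G$ in the frame
\begin{equation}\label{eq:frame}
n_1/\zeta_1,\quad n_2/\zeta_2,\quad K_0,\dots,K_r,\quad \zeta_1E^1,\quad\zeta_2E^2 .
\end{equation}

\begin{lem}\label{lem:frame}
The matrix $\hat G=\hat G_a$ extends to a smooth positive matrix on $\C^2$. Its determinant is a constant independent of the surface. Along \eqref{eq:mcf},
\begin{equation}\label{eq:hym}
\hat G^{-1}\partial_t\hat G=\sum_{i,j}A^{i\bar\jmath}\,\partial_{\bar\zeta_j}\big(\hat G^{-1}\partial_{\zeta_i}\hat G\big),\qquad A^{i\bar\jmath}=4g^{ij}\zeta_i\bar\zeta_j ,
\end{equation}
and the $A^{i\bar\jmath}$ are twice the entries of the last $2\times2$ block of $\hat G$.
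\end{lem}

\begin{proof}
Put $\varpi(v)=2\,d\ip vX-g(x(v),\cdot)$. Decomposing $v$ as $dX(x(v))$ plus an element of $\V_0$, one finds
\[
\|v\|^2=\tfrac12|x(v)|_g^2+|z(v)-dz(x(v))|^2+\tfrac12|\varpi(v)|_g^2 .
\]
Identify $\partial_i$ with $-\zeta_i\partial_{\zeta_i}$ and $dx^i$ with $-d\zeta_i/\zeta_i$. The right side is then a smooth Hermitian metric on $T^{1,0}\oplus\C^{1+r}\oplus\Lambda^{1,0}$ over $\C^2$. By \eqref{eq:gu},
\[
z(n_i)-\partial_iz=\cO(s_i),\qquad \varpi(n_i)_j=\partial_iu_j-\partial_ju_i+\partial_i\hat z\cdot\partial_j\hat z=\cO(s_is_j).
\]
So the vectors \eqref{eq:frame} correspond to smooth sections of the form $(-\partial_{\zeta_i},*,*)$, $(0,z(K_j),*)$ and $(0,0,-2d\zeta_i)$. These form a frame on all of $\C^2$.

The frame \eqref{eq:frame} differs from a constant one by a holomorphic matrix of determinant one. Equation \eqref{eq:gauss} is the Hermitian--Yang--Mills flow in the coordinates $x+\sqrt{-1}\vartheta$. That flow is invariant under holomorphic changes of frame and of coordinates, which gives \eqref{eq:hym}. Finally, $G(E^i,E^j)=2g^{ij}$.
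\end{proof}

\subsection{Uniform estimates}
Along \eqref{eq:mcf} we have
\begin{equation}\label{eq:ev}
(L-\partial_t)u_a=(L-\partial_t)\tau=1,\qquad (L-\partial_t)Q_p=4+2\tau(p)-2\tau .
\end{equation}
The last expression tends to $-\infty$ at infinity. This is the source of the following estimate.

\begin{lem}\label{lem:max}
Let $X$ solve \eqref{eq:mcf} on $[0,T]$. Let $v$ be as in \eqref{eq:sub}, and let $m\in\V^*$, $p\in\V$ and $N\ge1$. Suppose that
\[
W=\log\|v\|+m(X)-NQ_p
\]
is bounded above on $\ft\times[0,T]$. Then $W\le C+\max(0,\sup_{t=0}W)$, where $C$ depends only on upper bounds for $|h|$, $|X''|$, $|v|$, $|m|$, $|p|$ and $N$. On a translator, if $W$ is bounded above then $W\le C$.
\end{lem}

\begin{proof}
For $0<\varepsilon\le1$ the function $W_\varepsilon=W+\sum_a\exp(-u_a)-\varepsilon\tau$ attains its maximum, by \eqref{eq:proper}. Suppose that this happens at a positive time, or that $X$ is a translator. At the maximum point, \eqref{eq:sub} and \eqref{eq:ev} give
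\[
0\ge(L-\partial_t)W_\varepsilon\ge 2N\tau+\sum_a\exp(-u_a)\,|du_a|_g^2-C .
\]
So $\tau\le C$ there. By \eqref{eq:proper}, $|X|$ and all the $u_a$ are bounded there. The inequality then bounds $\|n_a\|^2=2|du_a|_g^2$ for every $a$.

It follows that a unit tangent vector $U$ has bounded products with all the $n_a$, so its component $U'$ is bounded. So is $U''$, since $-\ip{U''}{U''}=\ip{U'}{U'}-1$. Hence $\|v\|\le C$ and $W_\varepsilon\le C$ at the maximum point. If instead the maximum occurs at $t=0$, then $W_\varepsilon\le C+\sup_{t=0}W$. Now let $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{prop:est}
Consider either a solution of \eqref{eq:mcf} on $[0,T)$, with $T\le\infty$, or a sequence of translators with $X''=0$ whose heights converge to a point of $\cC$. Then, on compact subsets of each chart $\C^2$, the maps $Z$ are uniformly bounded in $C^\infty$ and the forms $\omega_g$ are uniformly positive.
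\end{prop}

\begin{proof}
In both cases $h$ and $X''$ are bounded. We can also choose the points $p_a$ of Lemma~\ref{lem:points} bounded, with a fixed $\delta>0$. For the sequence, it suffices to perturb the points belonging to the limit heights by small vectors in $\ft^*$.

\medskip\noindent\textbf{Step 1: bounds for $\hat G$.}
Fix $a$. The diagonal entries of $\hat G_a$ are $\|v\|^2\exp(2m(x))$, where $(v,m)$ is one of $(n_i,x^i)$, $(K_j,0)$ and $(E^i,-x^i)$. Expand $v$ in the frame of any chart and apply Lemma~\ref{lem:frame}. On the cone of that chart, $\log\|v\|+m$ differs by a bounded function from a maximum of linear functions. These maxima define a positively homogeneous function $\Phi$ on $\ft$ which depends only on the polygon and on $(v,m)$. It is convex on each cone and vanishes on $\sigma_a$.

Choose $N\ge1$ with $2N\delta\ge\Phi(\nu_{a'})$ for all $a'$. By \eqref{eq:Q}, for $p\in P_a^\delta$ the function $W$ is bounded above on each surface. This bound is locally uniform in $t$ and $p$. Lemma~\ref{lem:max} now gives the uniform estimate
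\begin{equation}\label{eq:key}
\log\|v\|+m\le C+NQ_p\qquad\text{for $p$ in any fixed bounded subset of }P_a^\delta .
\end{equation}

Given $x$, choose $a$ and $p$ by Lemma~\ref{lem:points}. Then \eqref{eq:key} bounds the diagonal of $\hat G_a$ at $x$. The determinant is constant, so $C^{-1}\le\hat G_a\le C$ at $x$. Moreover $x$ lies in a fixed compact part of chart $a$, where the same bounds hold for one fixed reference surface. Thus $G$ is uniformly equivalent on $\ft$ to the inner product of the reference surface. Consequently $C^{-1}\le\hat G\le C$ on compact subsets of every chart. In particular the forms $\omega_g$ are uniformly equivalent there to the Euclidean form.

\medskip\noindent\textbf{Step 2: derivatives of $\hat G$.}
The system \eqref{eq:hym} is now uniformly parabolic with scalar principal part. Once the spatial gradient of $\hat G$ is bounded, the Krylov--Safonov, $W^{2,p}$ and Schauder estimates \cite{Lie} bound all derivatives in the interior. Suppose that the interior gradient bound fails. Point-picking and parabolic rescaling then give a non-constant solution of \eqref{eq:hym} on $\C^2\times(-\infty,0]$ with $C^{-1}\le\hat G\le C$.

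For each constant vector $v$, the functions $v^*\hat Gv$ and $v^*\hat G^{-1}v$ are bounded subsolutions of $\partial_t-A^{i\bar\jmath}\partial_{\zeta_i}\partial_{\bar\zeta_j}$. Apply the weak Harnack inequality to the difference between such a function and its supremum. It shows that the function tends to its supremum in normalized measure on $B_\varrho\times(-3\varrho^2,-2\varrho^2)$ as $\varrho\to\infty$. By polarization, $\hat G$ tends in this sense to a constant matrix $\hat G_\infty$. Then $\hat G\le\hat G_\infty$ and $\hat G^{-1}\le\hat G_\infty^{-1}$ everywhere. So $\hat G$ is constant, a contradiction.

\medskip\noindent\textbf{Step 3: bounds for $Z$.}
The map $Z$ is determined by $h$ and the functions $u_1,u_2,\ip{K_j}X$. These functions are smooth on $\C^2$, and their gradients are bounded by Step~1. The $u_i$ vanish at $\zeta=0$. To bound the others at one point, apply \eqref{eq:key} at $x=0$, with $v=K_0$ and $p=Ae$ for a fixed large $A$. Since $\|K_0\|\ge1$ and $Q_p(0)=-|z(0)-z(p)|^2$, this bounds $\tau(0)$. By \eqref{eq:proper} it bounds $X(0)$.

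Thus all these functions are locally bounded. Each solves $(L-\partial_t)f=\mathrm{const}$, with coefficients controlled by Step~2. The Schauder estimates finish the proof.
\end{proof}

\section{Existence and uniqueness of translators}

\subsection{An inequality for the weighted area}
The orthogonal projection of an admissible surface to a positive $2$-plane is a diffeomorphism which does not decrease area. Indeed, the pulled-back metric dominates $g$. It also dominates a multiple of the metric induced by $|\cdot|$, which is complete. So the projection is a covering map.

\begin{prop}\label{prop:abp}
Let $\Sigma$ be a translator with heights $h$, weights $\bar\ell$ and weighted area $\cA$. Let $\Sigma^*$ be an admissible surface with heights $h^*$ and weighted area $\cA^*$. Then
\[
\log\cA^*\le\log\cA+\bar\ell\cdot(h^*-h).
\]
If equality holds, $\Sigma^*$ is a translate of $\Sigma$.
\end{prop}

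\begin{proof}
Put $k=\bar\ell\cdot(h^*-h)$. There is a function $f$ with slopes $h_a^*-h_a$ and $Lf=k$. To find it, start from any function with these slopes and correct it by solving a Poisson equation on a compact lift $M$. This is possible because $\lambda L$ is the transverse K\"ahler Laplacian, and \eqref{eq:flux} is the solvability condition.

For $x\in\ft$ let $\Psi(x)$ be the unique point $p\in\Sigma^*$ such that $x$ is a critical point of $\frac12Q_p+f$. This condition prescribes the projection of $p$ to the tangent plane of $\Sigma$ at $X(x)$. So $\Psi$ is well defined and smooth. Let $B$ be the Hessian of $\frac12Q_p+f$ at this critical point, viewed as a $g$-symmetric endomorphism. Differentiating $\ip{X-\Psi}{\partial_iX}+\partial_if=0$ shows that $B$ is the tangential part of $d\Psi$. The normal space is negative definite, so the Jacobian of $\Psi:\Sigma\to\Sigma^*$ satisfies $\operatorname{Jac}\Psi\le|\det B|$. By \eqref{eq:ev},
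\[
\tr B=2+\tau(\Psi)-\tau+k .
\]

Let $p\in\Sigma^*$. By \eqref{eq:Q}, the function $\frac12Q_p+f$ is linear on each cone up to a bounded term. Its rate of growth along $\nu_a$ is $h_a^*-\ip{n_a}p$, which is positive. It therefore has a minimum, and so $\Psi$ maps $\{B\ge0\}$ onto $\Sigma^*$. On this set $\det B\le\exp(\tr B-2)$. Hence
\[
\cA^*\le\int_{\{B\ge0\}}e^{-\tau(\Psi)}\operatorname{Jac}\Psi\,dA_g\le\int_\ft e^{k-\tau}dA_g=e^k\cA .
\]
Equality forces $B=\mathrm{Id}$ and $\operatorname{Jac}\Psi=1$ everywhere. Then the normal part of $d\Psi$ vanishes, and $d\Psi=dX$.
\end{proof}

Applying the proposition in both directions shows that \emph{two translators with the same heights, or with the same weights, are translates of each other}.

\subsection{Convergence of the flow}

\begin{thm}\label{thm:conv}
Every admissible surface is the initial value of a solution of \eqref{eq:mcf} on $[0,\infty)$. This solution converges smoothly in every chart to a translator with the same heights.
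\end{thm}

\begin{proof}
\textbf{Step 1: short-time existence.}
Write $X=X_0+(0,\chi+2f\cdot dz_0,f)$, where $f\in C^\infty(\bar\ft,\R^{1+r})$ and $\chi=\chi_idx^i$ is a smooth $1$-form in every chart. Thus $\chi_i=\cO(s_i)$, and $X$ has the slopes and heights of $X_0$. Its Hermitian form is
\[
\omega=\omega_0+(dJ\chi)^{1,1}+2f\cdot dd^cz_0-\sum_jdf^j\wedge d^cf^j .
\]
By \eqref{eq:Ly}, the flow \eqref{eq:mcf} is equivalent to
\begin{equation}\label{eq:sys}
\begin{aligned}
\partial_tf&=\Lambda_\omega dd^c(z_0+f)-z(e),\\
\partial_t\chi&=d(\log\det g+2\tau)-2\theta+2\,\partial_tf\cdot df+d^c\Lambda_\omega d\chi .
\end{aligned}
\end{equation}
The last term has been added freely, since it vanishes for invariant forms $\chi_idx^i$.

On a compact lift $M$, regard \eqref{eq:sys} as a quasilinear system for an arbitrary function $f$ and an arbitrary horizontal $1$-form $\chi$. Derivatives are taken horizontally, with respect to a fixed connection \eqref{eq:eta}. The coefficients are smooth, since $\log\det g_0+2\tau_0$ is smooth.

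We compute the principal symbol at $(f,\chi)=0$ on a unit horizontal covector $\varsigma$. There is no coupling between $f$ and $\chi$, and the symbol on $f$ is the identity. The terms $d\log\det g$, $d^c\Lambda_\omega d\chi$ and $-2\theta$ contribute the orthogonal projections of $\chi$ to $\varsigma$, to $J\varsigma$, and to their orthogonal complement. So the whole symbol is the identity. Add $\sum\mathcal L_{\xi_i}^2$ to both equations, for a basis $\xi_i$ of $\mathfrak v$. The system becomes strongly parabolic on $M$ near the initial value $0$, and has a unique smooth solution for a short time.

By uniqueness the solution is invariant under the torus and under the involution which reverses all angles. So $\chi=\chi_i(x)dx^i$, the added terms vanish, and we have solved \eqref{eq:mcf}.

\medskip\noindent\textbf{Step 2: long-time behaviour.}
By Proposition~\ref{prop:est}, a solution on a finite interval $[0,T)$ has an admissible limit at $T$, and can be continued. So it exists for all time, with uniform bounds. The first variation formula gives
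\[
\frac{d\cA}{dt}=\int_\ft\|(\partial_tX)^\perp\|^2e^{-\tau}dA_g .
\]
There is no boundary term, because $\ip{\partial_tX}{dX}=\frac12\partial_t\chi-\partial_tf\cdot df$ is smooth in the charts and $e^{-\tau}$ vanishes on the edges. Thus $\cA$ is non-decreasing and bounded.

For any $t_j\to\infty$, a subsequence of $X(t_j+\cdot)$ converges to a solution with constant $\cA$. Its velocity is tangent to the surface and lies in $\V_0$, so it vanishes. Hence every subsequential limit is a translator with heights $h$. Two such limits differ by a translation preserving the heights, that is, by an element of $\V''$. On each limit $X''$ is constant. This constant is the same for all limits, because the convex hull of the image of $X''$ does not increase. So the limit is unique.
\end{proof}

\subsection{Prescribing the K\"ahler class}

\begin{thm}\label{thm:moduli}
Every $\ell\in\cP$ is the vector of weights of a translator, which is unique up to translation.
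\end{thm}

\begin{proof}
Only existence remains. Let $\cR=\{h\in\R^d:\sum h_an_a=0\}$. This is the Euclidean orthogonal complement of the space of vectors $(\ip{n_a}v)_a$, $v\in\V$. So every surface can be translated to have $h\in\cR$. By Theorem~\ref{thm:conv} and Proposition~\ref{prop:abp}, each $h\in\cC\cap\cR$ belongs to exactly one translator with $X''=0$. Taking its weights defines a map
\[
\bar\ell:\cC\cap\cR\longrightarrow\cP .
\]
It is injective by Proposition~\ref{prop:abp}. It is continuous by Proposition~\ref{prop:est} and uniqueness. The set $\cP$ is convex and open in an affine space parallel to $\cR$. By invariance of domain the image is open, and it suffices to prove that it is closed. Suppose that $\ell^j=\bar\ell(h^j)$ converges to $\ell\in\cP$.

\medskip\noindent\textbf{Step 1: the heights are bounded.}
Since $h^j\in\cR$, the identity in \eqref{eq:proper} gives $\tau+\ell^j\cdot h^j\ge\varepsilon(|h^j|+|X'|)$, with $\varepsilon>0$ independent of $j$. Projecting to a positive plane in $\V'$ and integrating, we get
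\[
\log\cA^j-\ell^j\cdot h^j\le C-\varepsilon|h^j| .
\]
Proposition~\ref{prop:abp}, with a fixed surface $\Sigma^*$, bounds the left side from below. So $h^j$ and $\log\cA^j$ are bounded. Pass to a subsequence along which $h^j\to h$ and $\cA^j$ has a positive limit. After adding linear functions, the slopes $\kappa^j$ of the K\"ahler potentials $\psi^j$ converge to a point of $\cK$, because $\ell(\psi^j)=\cA^j\ell^j$.

\medskip\noindent\textbf{Step 2: the scalar curvature is bounded below.}
By Lemma~\ref{lem:points}, the linear conditions $p_a\in P_a^0$ and $u_a(p_a)=u_{a+1}(p_a)=0$ are solvable for each $h^j$. By Hoffman's bound for solvable linear systems \cite{Hof}, they have solutions with $|p_a|\le C|h^j|$.

Apply Lemma~\ref{lem:max} with $v=E^1\wedge E^2$, $m=-\tau$, $N=1$ and bounded $p\in P_a^0$. Up to a fixed constant, $W=-\log\lambda-Q_p$. This is bounded above on each surface by \eqref{eq:Q}. Hence $-\log\lambda\le C+Q_p$ uniformly in $j$. Part~2 of Lemma~\ref{lem:points}, with $\delta=0$, now gives $\lambda>2\lambda_0$ for a constant $\lambda_0>0$.

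\medskip\noindent\textbf{Step 3: the limit heights are admissible.}
Subtract $(0,2\lambda_0\,d\psi^j,0)$ from the $j$-th translator. The resulting surface has metric $(\lambda-2\lambda_0)D^2\psi^j$, so it is admissible. Thus $h^j-\lambda_0\kappa^j\in\cC$. For large $j$,
\[
h=(h^j-\lambda_0\kappa^j)+(\lambda_0\kappa^j+h-h^j)\in\cC+\cK\subset\cC .
\]
By continuity, $\bar\ell(h)=\ell$.
\end{proof}

\section{\texorpdfstring{$\nabla$}{Nabla}-Einstein manifolds and BHE threefolds}

\subsection{The toric classification}

\begin{proof}[Proof of Theorem~\ref{thm:orb}]
Let $\nu_a$ be the labelled normals of $S$. Write $\beta_j=\sum b_a^jD_a$, and let $\ell$ represent $\Omega$. Then $\sum\ell_a\nu_a=0$ and $\sum\ell_ab_a^j=0$ for $j\ge1$. By Lemma~\ref{lem:dict}, a null polygon exists exactly when $c_1^2+\sum\beta_j^2=0$. By Lemma~\ref{lem:fut}, the Futaki invariant then vanishes exactly when $\ell/\sum\ell_a\in\cP$. Equation \eqref{eq:gbox} is invariant under scaling of $\tilde\omega$. So the criterion follows from Proposition~\ref{prop:dict} and Theorem~\ref{thm:moduli}.

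Two solutions in $\Omega$ give translators which, after a shear, have the same polygon and the same weights. They are therefore translates. The two K\"ahler metrics then differ by a translation in $x$ and a constant factor. The factor is $1$ because the classes agree.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:flow}]
Let $M$ be as in part~1 of Theorem~\ref{thm:main}, normalized so that $c=1$. Let $\fg$ be the Lie algebra of the torus generated by $T^3$ and the flow of $\xi$. For $K\in\fg$, the form $\iota_K\tilde\omega$ is closed and so has an invariant primitive. Hence $\tilde\omega$ vanishes on the orbits, and $K$ is proportional to $\xi$ at a maximum of the primitive.

There are finitely many isotropy algebras $\fg_p$, and we have shown that $\fg$ is the union of the spaces $\fg_p+\R\xi$. So some $\fg_p$ has codimension one. It acts faithfully on $\ker\eta_p\cong\C^2$, so $\dim\fg=3$ and $\dim\fg_p=2$.

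We now use a theorem of Ishida \cite{Ish}. Suppose that a torus $T$ acts effectively and holomorphically on a compact connected complex manifold, and that $\dim T+\dim T_p$ equals the real dimension of the manifold for some $p$. Then the manifold is equivariantly biholomorphic to $X(\Delta)/\exp\mathfrak h$. Here $\Delta$ is a nonsingular fan whose rays generate the isotropy circles, and $\mathfrak h\subset\operatorname{Lie}(T)^\C$ is the subspace acting trivially. Moreover $\Delta$ projects to a complete fan in $\operatorname{Lie}(T)/\operatorname{Re}\mathfrak h$.

Apply this to $T^3\times S^1$ acting on $M\times S^1$. The rays lie in $\fg$, and $\mathfrak h$ is spanned by $\xi+\sqrt{-1}\,\partial$, where $\partial$ generates $S^1$. Dividing by $S^1$ exhibits $M$ as a lift of a fan, with $\mathfrak v=\R\xi$.

Write $\eta$ as in \eqref{eq:eta} and $\tilde\omega=dd^c\psi$. Since $\rho=-c\,d\eta$, the function $-\frac12\log\det D^2\psi-cz$ is affine. Its slopes are $1-cb_a$. So there is a linear form on $\fg$ equal to $1$ on every $v_a$ and to $c$ on $\xi$. The $v_a$ generate $\Lambda$, because $M$ is simply connected. In a suitable basis of $\Lambda$ we therefore have $v_a=(w_a,1)$ and $\xi=(o,1)$. This proves part~1.

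The same argument shows that a compatible $\nabla$-Einstein structure on $M(w,o)$ has $c=1$ and a toric transverse metric. By Proposition~\ref{prop:dict}, these structures are exactly those given by translators with $r=0$. Conditions \eqref{eq:crit} say that $(\nu_a,q_a,1)$ is a null polygon with $\ell/\sum\ell_a\in\cP$. Translations in $x$ are induced by the complex torus of $Y$. So parts~2 and~3 follow from Theorem~\ref{thm:moduli}.

Finally, the initial structure of Theorem~\ref{thm:flow} comes from an admissible surface, by \eqref{eq:bffg} and Lemma~\ref{lem:dict}. Its polygon is a shear of a balanced one, so it is balanced. Apply Theorem~\ref{thm:conv} and Proposition~\ref{prop:dict}.
\end{proof}

\subsection{Infinitely many diffeomorphism types}
We use the classification of Oh \cite{Oh6,Oh5}. Let $T^{n-2}$ act effectively on a compact simply connected spin $n$-manifold, with $k+3$ orbits whose isotropy group is $T^2$. Then the manifold is $\#_k(S^2\times S^3)$ if $n=5$, and $N_k$ if $n=6$.

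We also use the fact that a side of a balanced null polygon can be subdivided. The segment $[n_a,n_{a+1}]$ lies in an isotropic plane, so the new polygon is null. It is balanced, because a small amount of weight can be moved from the endpoints to the new vertices.

\begin{ex}\label{ex:5}
Let $r=0$ and $k\ge1$. Take
\[
w_1=(0,0),\quad w_2=(k,0),\quad w_3=(0,1),\quad w_4=(-1,3),\qquad o=\frac{(k-1,\,6k)}{12k-4},
\]
and $\nu_a=w_a-o$. The numbers $(12k-4)\Delta_a$ are
\[
6k^2,\qquad(2k-1)(3k-1),\qquad2(2k-1),\qquad3(3k-1),
\]
so the $\nu_a$ form a fan. For $r=0$, the numbers in the proof of Lemma~\ref{lem:dict} are
\[
\gamma_a=\frac{\det(w_a-w_{a-1},\,w_{a+1}-w_a)}{\Delta_{a-1}\Delta_a}.
\]
The numerators are $3k,\ k,\ 1-2k,\ 1$. Hence $(\gamma_a)$ is proportional to $(2k-1,\,1,\,-3k,\,k)$. The sum is zero, so a null polygon exists. Consider
\[
v=\frac{(6k-3)(n_1+n_3)+n_2+n_4}{12k-4}-e .
\]
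By the choice of $o$, this vector lies in $\ft^*$. It is orthogonal to $n_1-n_3$ and to $n_2-n_4$. Since $\nu_1-\nu_3$ and $\nu_2-\nu_4$ are independent, $v=0$. So the polygon is balanced.

Now divide $[n_1,n_2]$ into $k$ equal parts. We obtain a solution of \eqref{eq:crit} for the $k+3$ points
\[
(0,0),\ (1,0),\ \dots,\ (k,0),\ (0,1),\ (-1,3).
\]
Their consecutive differences are primitive and generate $\Z^2$.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:top5}]
A simply connected $\nabla$-Einstein $5$-manifold has $\operatorname{Hol}(\nabla)\subset\mathrm{SU}(2)$, so it is spin. Existence on $\#_k(S^2\times S^3)$ therefore follows from Example~\ref{ex:5}, Theorem~\ref{thm:main} and Oh's classification.

Conversely, by Smale's theorem \cite{Sm}, a compact simply connected spin $5$-manifold with torsion-free $H_2$ is $S^5$ or $\#_k(S^2\times S^3)$. The forms $H$ and $\tilde\omega$ are closed, and $\int_MH\wedge\tilde\omega=\int_M\eta\wedge d\eta\wedge\tilde\omega\ne0$ because $c\neq0$. This excludes $S^5$, as was already observed in \cite{St2}.
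\end{proof}

For threefolds we use the converse construction of \cite{ABLS}; see also \cite[Section 2]{ALL}. Suppose that $\tilde g$ is a transverse K\"ahler metric solving \eqref{eq:gbox} with $r=1$, and that $\eta^0,\eta^1$ are connection forms with curvatures $-\rho$ and $\pm\alpha_1$. Then $\frac R2\tilde g+(\eta^0)^2+(\eta^1)^2$ is a non-K\"ahler BHE metric, whose canonical Killing fields are vertical. By \eqref{eq:eta}, a balanced polygon with $r=1$ thus gives a BHE structure on any lift with $v_a=(\nu_a,b_a)$.

\begin{proof}[Proof of Theorem~\ref{thm:top6}]
1. The product of a $\nabla$-Einstein manifold with $S^1$ is BHE \cite[Section 5]{BFFG}. This covers $S^1\times\#_k(S^2\times S^3)$. For $N_k$ take $r=1$ and
\[
n_{1},n_3=\big((\pm1,0),(\pm2,0),(1,1)\big),\qquad n_{2},n_4=\big((0,\pm1),(0,\pm2),(1,-1)\big).
\]
This is a null polygon with $\sum n_a=4e$, and the vectors $v_a=(\nu_a,b_a)$ form a basis of $\R^4$. Divide $[n_1,n_2]$ into $k$ equal parts, and let $\Lambda$ have basis $v_1,\ (v_2-v_1)/k,\ v_3,\ v_4$. This is a simply connected lift of the subdivided fan. It carries a BHE structure, so it is spin. It is $N_k$ by Oh's classification.

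2. We use two facts from \cite{St2}. First, a simply connected regular example is $N_k$ with $k\le8$, and its base $S$ is a rational surface with $b_2(S)=k+1$. Second, a simply connected spin principal $T^2$-bundle over a rational surface with $b_2=k+1$ is $N_k$.

Suppose $k=2$. After an elementary transformation if necessary, $S$ is the blow-up of a Hirzebruch surface $\mathbb F_n$, $n\ge1$, at a point off the negative section. The fibrewise translations of $\mathbb F_n$ fixing this point form a normal unipotent subgroup of $\operatorname{Aut}_0(S)$ of dimension $n$. But $\operatorname{Aut}(S)$ is reductive whenever \eqref{eq:gbox} has a solution with $r=1$ \cite{ALL}. So $k\ne2$.

For existence, it suffices to solve \eqref{eq:gbox} with $r=1$ on a smooth toric surface with $d=k+3$ rays, with $\beta_1$ a non-zero real multiple of a rational class. Indeed, take the $T^2$-bundle whose Chern classes form a basis of the integral points of the plane spanned by $c_1$ and $\beta_1$. It is simply connected and spin, and it carries a regular BHE structure. Note that $c_1^2=12-d>0$.

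For $d=4,6,8,10$ there is a smooth fan invariant under $-\mathrm{Id}$. For $d=9$ there is one invariant under a rotation of order three. These fans are obtained from $\mathbb P^1\times\mathbb P^1$ and $\mathbb P^2$ by blowing up orbits of torus fixed points. In each case the invariant part of $H^2(S,\mathbb Q)$ has dimension at least two. Choose in it a K\"ahler class $\Omega$ and a non-zero class orthogonal to $\Omega$. The latter has negative square, so it has a real multiple $\beta_1$ with $\beta_1^2=-c_1^2$. The Futaki invariant is a covector fixed by the rotation, so it vanishes. Theorem~\ref{thm:orb} applies.

For $d=2m+1\in\{7,11\}$ we index the vertices by $-m\le a\le m$ and use the following data.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|cccccc}
&a&0&1&2&3&4&5\\\hline
&\nu_a&(1,1)&(0,1)&(-1,1)&(-1,0)&&\\
d=7&q_a&(\frac12,\frac12)&(\frac12,1)&(\frac12,\frac32)&(-\frac94,\frac14)&&\\
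&\ell_a&1&1&1&2&&\\\hline
&\nu_a&(1,1)&(0,1)&(-1,2)&(-1,1)&(-2,1)&(-1,0)\\
d=11&q_a&(\frac12,\frac12)&(\frac12,1)&(0,\frac12)&(-\frac12,\frac12)&(-\frac12,0)&(-\frac76,-\frac56)\\
&\ell_a&1&3&1&1&3&2
\end{array}
\]
The vectors $\nu_{-a}$ and $q_{-a}$ are obtained by exchanging the two coordinates, and $\ell_{-a}=\ell_a$. We set $b^1_a=0$ for $|a|<m$. We set $b^1_{\pm m}=\pm\sqrt{5/4}$ if $d=7$, and $b^1_{\pm m}=\pm\sqrt{1/6}$ if $d=11$.

All the $\Delta_a$ equal $1$, so both surfaces are smooth. Substitution shows that $n_a=(\nu_a,q_a,(1,b_a^1))$ is a null polygon with $\sum\ell_an_a=(\sum\ell_a)e$. The class $\beta_1$ is a multiple of $D_m-D_{-m}$, and it is non-zero since $\beta_1^2=-c_1^2$. Theorem~\ref{thm:moduli} and Proposition~\ref{prop:dict} give the required solutions.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABLS} V. Apostolov, G. Barbaro, K.-H. Lee and J. Streets, Rigidity results for non-K\"ahler Calabi--Yau geometries on threefolds, arXiv:2408.09648.
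\bibitem{ALL} V. Apostolov, A. Lahdili and K.-H. Lee, Pluriclosed 3-folds with vanishing Bismut Ricci form: general theory in the quasi-regular case, arXiv:2601.04937.
\bibitem{ALLR} V. Apostolov, A. Lahdili, K.-H. Lee and F. Rochon, A gluing construction of $Z$-extremal K\"ahler metrics and new examples of Bismut Hermitian-Einstein 3-folds, arXiv:2609.25250.
\bibitem{Bre} S. Brendle, The logarithmic Sobolev inequality for a submanifold in Euclidean space, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{Bri} B. Brienza, Generalized K\"ahler BHE threefolds, arXiv:2610.30130.
\bibitem{BFFG} B. Brienza, A. Fino, U. Fowdar and G. Grantcharov, Sasaki with torsion manifolds and string backgrounds, arXiv:2608.08781.
\bibitem{Cab} X. Cabr\'e, Elliptic PDE's in probability and geometry: symmetry and regularity of solutions, \emph{Discrete Contin. Dyn. Syst.} 20 (2008).
\bibitem{CGMS} C. Couzens, J. P. Gauntlett, D. Martelli and J. Sparks, A geometric dual of $c$-extremization, \emph{J. High Energy Phys.} 01 (2019), 212.
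\bibitem{Ding} Q. Ding, Entire spacelike translating solitons in Minkowski space, arXiv:1204.1826.
\bibitem{Don} S. Donaldson, Adiabatic limits of co-associative Kovalev--Lefschetz fibrations, in \emph{Algebra, Geometry, and Physics in the 21st Century}, Birkh\"auser, 2017.
\bibitem{Eck} K. Ecker, Interior estimates and longtime solutions for mean curvature flow of noncompact spacelike hypersurfaces in Minkowski space, \emph{J. Differential Geom.} 46 (1997).
\bibitem{FI} T. Friedrich and S. Ivanov, Parallel spinors and connections with skew-symmetric torsion in string theory, \emph{Asian J. Math.} 6 (2002).
\bibitem{FOW} A. Futaki, H. Ono and G. Wang, Transverse K\"ahler geometry of Sasaki manifolds and toric Sasaki--Einstein manifolds, \emph{J. Differential Geom.} 83 (2009).
\bibitem{GJS} M. Garcia-Fernandez, J. Jordan and J. Streets, Non-K\"ahler Calabi--Yau geometry and pluriclosed flow, arXiv:2106.13716.
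\bibitem{GK} J. P. Gauntlett and N. Kim, Geometries with Killing spinors and supersymmetric AdS solutions, \emph{Comm. Math. Phys.} 284 (2008).
\bibitem{Gui} V. Guillemin, Kaehler structures on toric varieties, \emph{J. Differential Geom.} 40 (1994).
\bibitem{Hit} N. Hitchin, The moduli space of special Lagrangian submanifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 25 (1997).
\bibitem{Hof} A. J. Hoffman, On approximate solutions of systems of linear inequalities, \emph{J. Res. Nat. Bur. Standards} 49 (1952).
\bibitem{Ish} H. Ishida, Complex manifolds with maximal torus actions, \emph{J. Reine Angew. Math.} 751 (2019).
\bibitem{LL} B. Lambert and J. D. Lotay, Spacelike mean curvature flow, \emph{J. Geom. Anal.} 31 (2021).
\bibitem{Lie} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{Oh6} H. S. Oh, 6-dimensional manifolds with effective $T^4$-actions, \emph{Topology Appl.} 13 (1982).
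\bibitem{Oh5} H. S. Oh, Toral actions on 5-manifolds, \emph{Trans. Amer. Math. Soc.} 278 (1983).
\bibitem{PR} F. Podest\`a and A. Raffero, New inhomogeneous Bismut Hermitian-Einstein threefolds with large symmetry group, arXiv:2610.37102.
\bibitem{Sm} S. Smale, On the structure of 5-manifolds, \emph{Ann. of Math.} 75 (1962).
\bibitem{SX} J. Spruck and L. Xiao, Entire downward translating solitons to the mean curvature flow in Minkowski space, arXiv:1505.01581.
\bibitem{St1} J. Streets, Pluriclosed flow, Born--Infeld geometry, and higher integrability results for generalized K\"ahler manifolds, \emph{Comm. Partial Differential Equations} 41 (2016).
\bibitem{St2} J. Streets, Topology of low-dimensional generalized Ricci solitons and string backgrounds, arXiv:2608.25829.
\bibitem{TW} A. Tamburelli and M. Wolf, Planar minimal surfaces with polynomial growth in the $\mathrm{Sp}(4,\R)$-symmetric space, arXiv:2002.07295.
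\bibitem{Wa} M.-T. Wang, Gauss maps of the mean curvature flow, \emph{Math. Res. Lett.} 10 (2003).
\bibitem{WZ} X.-J. Wang and X. Zhu, K\"ahler--Ricci solitons on toric manifolds with positive first Chern class, \emph{Adv. Math.} 188 (2004).
\end{thebibliography}

\end{document}
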